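# Commutative algebraic groups over imperfect fields: homological dimension and Dieudonné theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the category of commutative algebraic groups over an imperfect field $k$ has homological dimension $\max(3,\operatorname{cd}(k)+1)$. With the theorems of Serre, Oort and Milne, this determines the homological dimension over every field. We classify commutative affine algebraic groups, including the pseudo-reductive ones, by modules over a Cohen ring, and we compute $\operatorname{Ext}^*(U,\mathbb G_m)$ for every unipotent group $U$. We deduce a presentation of $\operatorname{Ext}^2(\mathbb G_a,\mathbb G_m)$, answer Totaro's question on unipotent quotients of pseudo-reductive groups, and show that Brion's higher profinite homotopy functors vanish over every field.

## 1. Introduction

A *group* means a commutative group scheme of finite type over a field $k$. Groups form an abelian category $\mathcal C_k$, and $\operatorname{Ext}^n$ denotes Yoneda Ext in it. Let $\Gamma=\operatorname{Gal}(k_s/k)$ and let $\operatorname{cd}(k)$ be its cohomological dimension.

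Brion [Br1] showed that the difficulties caused by imperfect fields become tractable when isogenies are inverted. This paper treats $\mathcal C_k$ itself.

### 1.1. Homological dimension

For algebraically closed $k$, Serre [Se] and Oort [Oo] showed that $\operatorname{hd}\mathcal C_k$ is $1$ in characteristic $0$ and $2$ in characteristic $p$. For perfect $k$, Milne [Mi] obtained $\operatorname{cd}(k)+1$ and $\max(2,\operatorname{cd}(k)+1)$ respectively.

Hazewinkel and Oort [HO] took up the imperfect case in 1972. Over any field, Brion proved that the quotient of $\mathcal C_k$ by finite groups has dimension $1$ [Br1], and he computed the dimensions of other isogeny categories [Br2]. He records the determination of $\operatorname{hd}\mathcal C_k$ for imperfect $k$ as open [Br2, §1].

**Theorem A.** *If $k$ is imperfect, then $\operatorname{hd}\mathcal C_k=\max(3,\operatorname{cd}(k)+1)$.*

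The answer does not depend on $[k:k^p]$, which may be infinite.

### 1.2. Classification

From now on $k$ has characteristic $p>0$ and perfect closure $K$. A *$p$-group* is a group killed by a power of $p$. It need not be finite.

Schoeller [Sc] and Takeuchi [Ta] described unipotent groups, respectively affine groups, by modules over certain noncommutative rings. There are also Dieudonné theories for finite groups over imperfect bases, for example [BM, dJ, KM]. Nevertheless, extensions with unipotent quotient, and commutative pseudo-reductive groups in particular, are described as largely unknown in [Br1] and [To]. We give a classification in which these extensions can be computed.

Fix a $p$-basis $(t_i)_{i\in I}$ of $k$. Let $\Lambda\subset W(k)$ be the Cohen subring containing the Teichmüller lifts of the $t_i$, again written $t_i$. It carries the Witt Frobenius $\sigma$ and the derivations $\partial_i=t_i\,\partial/\partial t_i$. For a $\Lambda$-module $N$, put $N'=\sigma^*N=\Lambda\otimes_{\sigma,\Lambda}N$, and define $\iota:N\to N'$ by $\iota\nu=1\otimes\nu$.

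**Definition.** A *Dieudonné module* is a $\Lambda$-module $N$, killed by a power of $p$, with the following data.

* Linear maps $f:N'\to N$ and $v:N\to N'$ with $fv=p$ and $vf=p$. We put $F=f\iota$ and $\varphi=\iota f$, and require $N$ to be finitely generated over $\Lambda[F]$.
* A connection on $N'$: additive maps $\nabla_i:N'\to N'$, almost all zero on any given element, with $\nabla_i(ay)=\partial_i(a)y+a\nabla_iy$. We require
$$\nabla_i\,\iota=\varphi\,\nabla_i\,v.\tag{1}$$

Morphisms are the linear maps compatible with $f$, $v$ and $\nabla$. We call $N$ *nilpotent* if some iterate $v^m:N\to\sigma^{m*}N$ is zero.

**Theorem B.** *There is an anti-equivalence $G\mapsto N(G)$ between $p$-groups over $k$ and Dieudonné modules. Unipotent groups correspond to nilpotent modules. For nilpotent $(N,f,v)$ the connection exists and is unique, and it may be omitted from the data.*

Let $H^j(N)$ be the cohomology of the following complex, in degrees $0,1,2$:
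$$N\xrightarrow{\ d^0\ }N'\oplus N'^{(I)}\xrightarrow{\ d^1\ }N'^{(I)},\tag{2}$$
$$d^0\nu=\big(v\nu-\iota\nu,\ (\nabla_iv\nu)_i\big),\qquad d^1(y,w)=(\nabla_iy-w_i+\varphi w_i)_i .$$
Put $R=\operatorname{End}(\mathbb G_a)=k[F]$, where $Fa=a^pF$.

**Theorem C.**

1. *For every unipotent group $U$ and every $j\ge0$, there is a natural isomorphism $\operatorname{Ext}^j(U,\mathbb G_m)\cong H^j(N(U))$.*
2. *The right $R$-module $\operatorname{Ext}^2(\mathbb G_a,\mathbb G_m)$ has generators $\{a\}$, for $a\in k$, and defining relations*
$$\{a+b\}=\{a\}+\{b\},\quad \{ab\}=\{a\}b+\{b\}a,\quad \{a\}F=0,\quad \{a\}a^{p-1}F=\{a\}.$$

The idea that this module should have a presentation by symbols over every field is Totaro's [To, Question 7.4]. When $[k:k^p]=p$, Rosengarten identified the corresponding fppf Ext group with $\Omega^1_k$ [Ro1, Prop. 2.7.6].

The $t_i$ are also a $p$-basis of $k_s$. Let $\Lambda_s$ be the corresponding Cohen ring, and put $N_s=\Lambda_s\otimes_\Lambda N$. A smooth connected affine group is *pseudo-reductive* if it has no nonzero smooth connected unipotent subgroup.

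**Corollary D.**

1. *Affine groups over $k$ are anti-equivalent to triples $(X,N,c)$. Here $X$ is a finitely generated abelian group with continuous $\Gamma$-action, $N$ is a nilpotent Dieudonné module, and $c:X\to H^1(N_s)$ is a $\Gamma$-homomorphism.*
2. *The group is smooth and connected if and only if $X$ is torsion-free, $f$ is injective, and $F$ fixes no nonzero element of $N_s$.*
3. *In that case, let $(y^l,w^l)_l$ be cocycles representing generators of $c(X)$. The group is pseudo-reductive if and only if only finitely many $\Lambda_s$-linear maps $u:N_s\to k_s$ satisfy $u(F\nu)=u(\nu)^p$ and $u(fw^l_i)=0$ for all $\nu,i,l$.*

An arbitrary group is glued from a semi-abelian variety and a torsion group. Indeed, for suitable $m\ge 1$ the group $S=mG$ is divisible, hence semi-abelian [Br1, §1], and $G=(S\times G[m])/S[m]$. The prime-to-$p$ part of $G[m]$ is a finite Galois module, and Theorem B describes its $p$-part.

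### 1.3. Two further questions

A smooth connected unipotent group $U$ is *wound* if $\operatorname{Hom}(\mathbb G_a,U)=0$.

**Theorem E.** *If $[k:k^p]=p$, every wound group is the quotient of a commutative pseudo-reductive group by its maximal torus.*

This answers [To, Question 9.11]. Totaro proved it in dimension one, and Rosengarten [Ro2] proved it for groups killed by $p$. The hypothesis on $k$ cannot be dropped [To, Example 9.7].

For a pro-algebraic group $G$, let $\varpi_0(G)$ be its largest profinite quotient. Let $\varpi_i$ be the left derived functors of $\varpi_0$. Brion proved that $\varpi_i=0$ for $i\geq2$ over perfect fields, and considered it very likely that $\varpi_2\ne0$ over imperfect fields [Br3, §1]. In fact the vanishing persists.

**Theorem F.** *Over every field, $\varpi_i=0$ for $i\ge2$. Equivalently, $\varpi_1$ is left exact.*

**Sources of ideas.** The reduction to torsion groups follows [Br2]. Our Dieudonné modules are modelled on the $F$-gauges of Fontaine and Jannsen, and (2) on the syntomic complexes of Fontaine–Messing and Kato. The equations in §4 come from Cartier's theory of logarithmic derivatives, and for one variable they appear in work of Oesterlé. The relation between symbols and differential forms goes back to Witt and Kato.

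## 2. Preliminaries

We use the following standard facts. Write $W_n$ for the group of Witt vectors of length $n$, embedded in $W_{n+1}$ by the shift.

**(P1)** An affine group is canonically an extension of a unipotent group by a group $D(X)$ of multiplicative type, with character module $X$. The extension splits over a perfect field. There are no nonzero homomorphisms between the two types, in either direction [DG, IV.3.1.1, IV.2.2.4]. Every $p$-group is affine.

**(P2)** Every unipotent group embeds in a product of groups $W_n$ [DG, V.1.2.5]. So it has a finite filtration whose quotients have zero Verschiebung. The functor $\operatorname{Hom}(-,\mathbb G_a)$ is an anti-equivalence from groups with zero Verschiebung to finitely generated left $R$-modules [DG, IV.3.6.7]. Left ideals of $R$ are principal, so such a group has a resolution
$$0\to U\to\mathbb G_a^r\to\mathbb G_a^s\to0.\tag{3}$$
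The left $R$-module $\operatorname{Ext}^1(\mathbb G_a,\mathbb G_a)$ is free of rank one [DG, II.3.4.6].

**(P3)** Over $K$, the functor $M(U)=\varinjlim\operatorname{Hom}(U,W_n)$ is an exact anti-equivalence from unipotent groups to finitely generated modules over the Dieudonné ring $\mathbb D=W(K)[F,V]$ on which $V$ is nilpotent [DG, V.1.4.3]. For $g:U\to W_n$ and $c\in W_n(K)$, the composite of $g$ with multiplication by $c$ is
$$c\circ g=\sigma^{n-1}(c)\cdot g.\tag{4}$$

**(P4)** Ext over an algebraic extension of $k$ is the direct limit of Ext over the finite subextensions. Frobenius and Verschiebung are natural transformations of exact functors. Hence for $\xi\in\operatorname{Ext}^n(G,H)$ we have
$$V_H\,\xi^{(p)}=\xi\,V_G,\qquad V_H^m\,\xi^{(p^m)}F_G^m=p^m\xi .$$
The twist $\xi^{(p^m)}$ vanishes exactly when $\xi$ vanishes over $k^{1/p^m}$. So a class that vanishes over $K$ is killed by a power of $p$.

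**Lemma 2.1.** *Let $k'/k$ be finite, let $\operatorname{Res}_{k'/k}$ be Weil restriction, and let $H$ be a smooth $k'$-group. Then adjunction gives*
$$\operatorname{Ext}^n_k(G,\operatorname{Res}_{k'/k}H)\cong\operatorname{Ext}^n_{k'}(G_{k'},H).$$

*Proof.* First, every $k'$-group $A$ embeds in a smooth one. Over the algebraic closure, $A=A_{\rm red}+Z$ with $Z$ finite. Embed $Z$ in a product $Z'$ of groups $W_n$ and $\mathbb G_m$. The pushout $(A\times Z')/Z$ contains $A$, and it is smooth because it is a quotient of $A_{\rm red}\times Z'$. This embedding is defined over a finite extension of $k'$. Weil restriction to $k'$ then gives the claim.

Quotients of smooth groups are smooth. Weil restriction preserves smooth surjections [CGP, A.5.4], so it is exact on short exact sequences of smooth groups. It therefore has a right derived functor on bounded derived categories, computed by smooth resolutions. This functor is right adjoint to the exact functor of base change, which proves the lemma. ∎

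We record three consequences.

**(a)** For $L/k$ algebraic, $\operatorname{Ext}_L^n(G_L,\mathbb G_a)=L\otimes_k\operatorname{Ext}_k^n(G,\mathbb G_a)$.

**(b)** $\operatorname{Ext}^1_k(G,\mathbb Z/p^n)=\operatorname{Ext}^1_K(G_K,\mathbb Z/p^n)$, since purely inseparable Weil restriction does not change constant groups.

**(c)** Let $T$ be a torus and $k'/k$ a finite purely inseparable extension. The group $Q_{k'}=(\operatorname{Res}_{k'/k}T_{k'})/T$ is unipotent [CGP, A.5.11], and there is an exact sequence
$$\operatorname{Ext}^{n-1}_{k'}(G,T)\to\operatorname{Ext}_k^{n-1}(G,Q_{k'})\to\operatorname{Ext}_k^n(G,T)\to\operatorname{Ext}^n_{k'}(G,T).\tag{5}$$

**Lemma 2.2.** *Let $T$ be a torus, $k'=k(a_1,\dots,a_m)$ a finite extension, and $q$ a power of $p$. Put $k''=k(a_1^{1/q},\dots,a_m^{1/q})$. Then $\operatorname{Res}_{k'/k}T_{k'}\subset q\cdot\operatorname{Res}_{k''/k}T_{k''}$.*

*Proof.* The groups are smooth, so it suffices to check on $\bar k$-points, where $T$ is split. The $q$-th powers in $k''\otimes_k\bar k$ form a subring containing $\bar k$ and the $a_j$. So every unit of $k'\otimes_k\bar k$ is the $q$-th power of a unit of $k''\otimes_k\bar k$. ∎

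By the descending chain condition, every group $G$ lies in an exact sequence
$$0\to G[p^m]\to G\to D\to0,\qquad D=p^mG=pD.\tag{6}$$

**Lemma 2.3.** *Let $H$ be a $p$-group. If $\operatorname{Ext}^n(G,H)=0$ for all $p$-groups $G$, then this holds for all groups $G$.*

*Proof.* By (6) it suffices to treat $D$ with $pD=D$. Let $q$ be a power of $p$ killing $H$. The sequence $0\to D[q]\to D\xrightarrow{q}D\to0$ shows that $\operatorname{Ext}^n(D,H)$ injects into $\operatorname{Ext}^n(D[q],H)=0$. ∎

## 3. The homological dimension

**Lemma 3.1** (compare [Oo, HO])**.** *For every group $G$, we have $\operatorname{Ext}^n(G,\mathbb G_a)=0$ for $n\ge2$. If $U$ is unipotent, then $\operatorname{Ext}^n(G,U)=0$ for $n\ge3$.*

*Proof.* The second statement follows from the first by (P2). For the first, (a) lets us assume $k=\bar k$. Then $\operatorname{hd}\mathcal C_k=2$, so only $n=2$ matters, and $\operatorname{Ext}^2(G,-)$ is right exact. By Lemma 2.3 we may assume $p^rG=0$.

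Multiplication by $p^r$ maps $W_{r+1}$ onto its subgroup $\mathbb G_a$. So the image of any $\xi\in\operatorname{Ext}^2(G,\mathbb G_a)$ in $\operatorname{Ext}^2(G,W_{r+1})$ is divisible by $p^r$, hence zero. Since $W_{m+1}/\mathbb G_a=W_m$, the class $\xi$ comes from $\varinjlim_m\operatorname{Ext}^1(G,W_m)$. This limit vanishes by (P1) and the exactness of $M$. ∎

**Proposition 3.2.** *If $G$ is a $p$-group and $T$ is a torus, then $\operatorname{Ext}^n(G,T)=0$ for $n\ge3$.*

*Proof.* Let $q$ be a power of $p$ killing $G$. Over $\bar k$, the group $\operatorname{Ext}^1(G,T)$ vanishes by (P1) and character theory. The group $\operatorname{Ext}^2_{\bar k}(G,T)$ is divisible by right exactness and is killed by $q$, so it also vanishes. Milne's spectral sequence [Mi],
$$H^a(\Gamma,\operatorname{Ext}^b_{\bar k}(G,T))\Rightarrow\operatorname{Ext}_K^{a+b}(G,T),$$
together with $\operatorname{cd}_p\Gamma\le1$, now gives $\operatorname{Ext}^n_K(G,T)=0$ for $n\ge2$.

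Let $\xi\in\operatorname{Ext}^n_k(G,T)$ with $n\geq 3$. By (5) it is the image of a class $\eta\in\operatorname{Ext}^{n-1}(G,Q_{k'})$, for some finite $k'\subset K$. If $n\ge4$, then $\eta=0$ by Lemma 3.1.

Let $n=3$. By Lemma 2.2, choose a finite $k''\subset K$ with $Q_{k'}\subset qQ_{k''}$. Let $Y\subset Q_{k''}$ be the preimage of $Q_{k'}$ under $q$. The epimorphism $q:Y\to Q_{k'}$ has unipotent kernel, so $\eta$ lifts to $\operatorname{Ext}^2(G,Y)$ by Lemma 3.1. The image of $\eta$ in $\operatorname{Ext}^2(G,Q_{k''})$ is therefore divisible by $q$, hence zero. This image also maps to $\xi$, so $\xi=0$. ∎

**Proof of Theorem A.** Let $n\ge4$. We first show that $\operatorname{Ext}^n(G,H)=0$ whenever $H$ is a $p$-group. By Lemma 2.3 we may assume that $G$ is a $p$-group. By (P1) and Lemma 3.1 we may assume that $H$ is of multiplicative type. Then $H$ is the kernel of an epimorphism of tori, and Proposition 3.2 applies.

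Now let $H$ be arbitrary, and let $D=p^mH$ be as in (6). By the previous paragraph, $\operatorname{Ext}^n(G,H)$ injects into $\operatorname{Ext}^n(G,D)$. The $p$-torsion of the latter is a quotient of $\operatorname{Ext}^n(G,D[p])=0$. So $\operatorname{Ext}^n_k(G,H)$ has no $p$-torsion, and by (P4) it injects into $\operatorname{Ext}^n_K(G,H)$. Thus
$$\operatorname{hd}\mathcal C_k\le\max(3,\operatorname{hd}\mathcal C_K).$$

Conversely, every nonzero Yoneda class over $K$ is defined over some $k^{1/p^m}$, and this field is isomorphic to $k$. Hence $\operatorname{hd}\mathcal C_k\ge\operatorname{hd}\mathcal C_K$.

Finally, $\operatorname{Ext}^2(\mathbb G_a,\mathbb G_m)$ is killed by $p$, so the Kummer sequence embeds it in $\operatorname{Ext}^3(\mathbb G_a,\mu_p)$. It is nonzero for imperfect $k$ by Corollary 4.2 below. Hence $\operatorname{hd}\mathcal C_k=\max(3,\operatorname{hd}\mathcal C_K)$, and Milne's formula for $K$ finishes the proof. ∎

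## 4. Symbols and $\operatorname{Ext}^2(\mathbb G_a,\mathbb G_m)$

For unipotent $U$, write $E^j(U)=\operatorname{Ext}^j(U,\mathbb G_m)$. Then $E^0(U)=0$, and $E^j(U)=0$ for $j\ge3$ by Proposition 3.2. Also $E^1(\mathbb G_a)=0$, because affine spaces have trivial Picard group and constant units.

**Symbols.** Let $g:U_K\to W_n$ be a homomorphism. Pull back the sequence
$$0\to\mathbb Z/p^n\to W_n\xrightarrow{F-1}W_n\to0$$
along $g$. By (b), this gives a class $\chi(g)\in\operatorname{Ext}^1_k(U,\mathbb Z/p^n)$.

For $b\in k^\times$, let $\kappa_n(b)\in E^1(\mathbb Z/p^n)$ be the class of $(\mathbb G_m\times\mathbb Z)/\langle(b^{-1},p^n)\rangle$. Define the Yoneda product
$$\langle g,b\rangle=\kappa_n(b)\,\chi(g)\in E^2(U).$$
This is compatible with $W_n\subset W_{n+1}$. It defines a biadditive pairing on $M(U_K)\times k^\times$, natural in $U$, with $\langle Fg,b\rangle=\langle g,b\rangle$.

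Let $\Omega=\Omega^1_{k/\mathbb F_p}$. We identify $\Omega\otimes_kR$ with $R^{(I)}$ using the basis $d\log t_i$. Let $B$ be the set of nonzero, finitely supported $\alpha\in\{0,\dots,p-1\}^I$.

**Proposition 4.1.** *There is an exact sequence of right $R$-modules*
$$0\to R^{(I)}\oplus R^{(B)}\xrightarrow{\ \rho\ }\Omega\otimes_kR\xrightarrow{\ \tau\ }E^2(\mathbb G_a)\to0,$$
*where $\rho(z,y)_i=(F-1)z_i+\sum_\alpha\alpha_it^\alpha Fy_\alpha$ and $\tau(d\log b\otimes r)=\langle r,b\rangle$.*

*Proof.* For finite $J\subset I$, put $k_J=k(x_i:i\in J)$ with $x_i^p=t_i$. Put $Q_J=(\operatorname{Res}_{k_J/k}\mathbb G_m)/\mathbb G_m$, and let $B_J\subset B$ consist of the $\alpha$ supported on $J$.

*Step 1: reduction to $Q_J$.* Verschiebung is zero on $\mathbb G_a$ and invertible on $\mathbb G_m$. By (P4), every class in $E^2(\mathbb G_a)$ vanishes over $k^{1/p}=\bigcup k_J$. By (5), $E^2(\mathbb G_a)$ is the increasing union of the groups $\operatorname{Ext}^1(\mathbb G_a,Q_J)$. The same sequence gives $\operatorname{Hom}(\mathbb G_a,Q_J)=0$.

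*Step 2: equations for $Q_J$.* Let $A$ be a $k$-algebra. Consider the $A$-linear derivations $\theta_i=x_i\,\partial/\partial x_i$ of $A\otimes k_J$. For a unit $u$, put $h_i=\theta_i(u)/u$. Since $\theta_ih_j=\theta_jh_i$, there are unique $z_i,y_\alpha\in A$ with
$$h_i=z_i+\sum_{\alpha\in B_J}\alpha_iy_\alpha x^\alpha .$$
We have $\theta_i^p=\theta_i$, and the operator $\theta_i+h_i$ is conjugate to $\theta_i$ by $u$. Jacobson's formula
$$(\theta_i+h_i)^p=\theta_i^p+h_i^p+\theta_i^{p-1}(h_i)$$
therefore gives $h_i^p=h_i-\theta_i^{p-1}(h_i)=z_i$. Explicitly,
$$z_i^p-z_i+\sum_\alpha\alpha_it^\alpha y_\alpha^p=0 .$$
So $u\mapsto(z,y)$ is a homomorphism from $\operatorname{Res}_{k_J/k}\mathbb G_m$ to the kernel of the epimorphism $\rho:\mathbb G_a^J\times\mathbb G_a^{B_J}\to\mathbb G_a^J$. The kernel of this homomorphism is $\mathbb G_m$.

Over $K$, replace the coordinate $y_\alpha$, for $\alpha$ the $i$-th unit vector, by the linear form $h_i=z_i+\sum\alpha_it^{\alpha/p}y_\alpha$. The equations become $z_i=h_i^p$. So $\ker\rho$ is smooth and connected of dimension $|B_J|=\dim Q_J$. Hence $Q_J=\ker\rho$.

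*Step 3: the exact sequence.* Apply $\operatorname{Ext}^*(\mathbb G_a,-)$ to this resolution of $Q_J$. The matrix $\rho$ acts injectively on vectors over $R$, because $\operatorname{Hom}(\mathbb G_a,Q_J)=0$. It therefore also acts injectively on vectors over the free left module $\operatorname{Ext}^1(\mathbb G_a,\mathbb G_a)$. Thus
$$\operatorname{Ext}^1(\mathbb G_a,Q_J)=\operatorname{coker}\big(\rho:R^J\oplus R^{B_J}\to R^J\big).$$
Passing to the union over $J$ gives the exact sequence.

*Step 4: the map $\tau$.* Given $b$, choose $J$ with $u=b^{1/p}\in k_J$. Let $(z,y)\in Q_J(k)$ be the image of $u$. Then $z_i=h_i^p=\partial_i(b)/b$, so $d\log b=\sum z_i\,d\log t_i$.

The point $(z,y)$ defines a map $\mathbb Z/p\to Q_J$, along which the extension $\operatorname{Res}_{k_J/k}\mathbb G_m$ pulls back to $\kappa_1(b)$. Moreover $\rho(\lambda z,\lambda y)=(\lambda^p-\lambda)z$. So $\lambda\mapsto(\lambda z,\lambda y)$ maps the Artin–Schreier sequence to the resolution of $Q_J$. Consequently the class of $(z_ir)_i$ in $\operatorname{Ext}^1(\mathbb G_a,Q_J)$ is the pushout of $\chi(r)$. Its image in $E^2(\mathbb G_a)$ is $\langle r,b\rangle$. ∎

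**Proof of Theorem C(2).** Let $C$ be the Cartier operator on closed forms. The image of $\rho$ is generated by the elements $\omega\otimes F-C\omega\otimes1$, for $\omega=d\log t_i$ and $\omega=dt^\alpha$. Multiplying $\omega$ by $c^p$ multiplies such an element by $c$ on the right.

These $\omega$ span the closed forms over $k^p$. So do the forms $da$ and $a^{p-1}da$, for which $C(da)=0$ and $C(a^{p-1}da)=da$. Put $\{a\}=\tau(da\otimes1)$. The first two relations of the theorem present $\Omega\otimes_kR$, and the last two generate the image of $\rho$. ∎

**Corollary 4.2.** *The map $\Omega\to E^2(\mathbb G_a)$, $\omega\mapsto\tau(\omega\otimes1)$, is injective. If $[k:k^p]=p$, it is bijective, and $F$ acts on $\Omega$ as $C$.*

*Proof.* Suppose $\rho(z,y)_i\in k\subset R$. If $z_i$ has leading term $aF^d$ with $a\neq0$, then the coefficient of $F^{d+1}$ in $\rho(z,y)_i$ lies in $a^p+\sum_{\alpha\in B}t^\alpha k^p$, so it is nonzero. Hence $z_i=0$, and $\rho(z,y)_i\in k\cap RF=0$. This proves injectivity.

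If $[k:k^p]=p$, every form is closed. So $\tau(\omega\otimes F)=\tau(C\omega\otimes1)$ for all $\omega$, which gives the rest. ∎

## 5. Dieudonné modules of unipotent groups

**The Cohen ring.** Put $\Lambda_n=\Lambda/p^n\subset W_n(k)$. If $\tilde a\in\Lambda$ lifts $a\in k$ and $j<n$, then in $W_n(k)$
$$p^j\tilde a^{\,p^{n-1-j}}=p^j[a]^{p^{n-1-j}}=\sigma^{n-1}V^j[a].$$
So $\sigma^{n-1}W_n(k)\subset\Lambda_n$. The subring of $\Lambda_n$ generated by $\sigma^nW_n(k)$ and the $t_i$ surjects onto $k$, so it equals $\Lambda_n$. Thus
$$\Lambda_n\text{ is additively generated by the }\sigma^n(c)\,t^\alpha,\qquad c\in W_n(k),\ \alpha\in\mathbb N^{(I)}.\tag{7}$$
In particular $\sigma(\Lambda)\subset\Lambda$.

The module $\Omega^1_{\Lambda_n}$ is free on the $dt_i$ (see [BM, §1]), and this defines the $\partial_i$. They kill $\sigma^nW_n(k)$, which is spanned by the elements $p^j\tilde a^{\,p^{n-j}}$. So (7) gives $\partial_i\sigma=p\,\sigma\partial_i$. It follows that both sides of (1) obey the same Leibniz rule, so (1) can be checked on generators of $N$.

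The maps $\sigma:\Lambda\to\Lambda$ and $\Lambda\to W(K)$ are faithfully flat. The ring $\Lambda_n[F]$ is left noetherian, since $R$ is. Hence Dieudonné modules form an abelian category $\mathcal D$. Let $\mathcal N$ be the abelian category of nilpotent triples $(N,f,v)$, defined in the same way but without a connection.

For unipotent $U$, put $M=M(U_K)$ and define
$$N(U)=\text{the $\Lambda$-span in $M$ of the homomorphisms }U\to W_n\text{ defined over }k .$$
On $M$ we have the linear maps $f(a\otimes g)=a\cdot Fg$ and $v(g)=1\otimes Vg$.

**Proposition 5.1.** *We have $W(K)\otimes_\Lambda N(U)=M(U_K)$. The maps $f$ and $v$ make $U\mapsto N(U)$ an exact contravariant functor to $\mathcal N$.*

*Proof.* First let $U=W_n$. Then $M=\mathbb D/\mathbb DV^n$, generated by the identity map $e$. Let $L^0$ be the $\mathbb Z_p$-span of the elements $F^je$ and $V^je$. Then $M=W(K)\otimes_{\mathbb Z_p}L^0$, and $L=\Lambda\otimes_{\mathbb Z_p}L^0$ is contained in $N(W_n)$.

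We show by induction on $m$ that every $k$-homomorphism $g:W_n\to W_m$ lies in $L$. We may assume $m\le n$, since $V^ng=0$. The first coordinate of $g$ kills the image of Verschiebung, so it has the form $\sum a_jx_0^{p^j}$. Let $\pi:W_n\to W_m$ be the truncation. Then $g-\sum[a_j]\circ F^j\pi$ factors through $W_{m-1}$. By (4),
$$[a_j]\circ F^j\pi=\sigma^{m-1}[a_j]\cdot F^jV^{n-m}e .$$
This lies in $L$, because $\sigma^{m-1}[a_j]\in\Lambda_m$ and $p^m$ kills $V^{n-m}e$. So $N(W_n)=L$.

For general $U$, choose an exact sequence $0\to U\to S\to S_1$ with $S$ and $S_1$ products of Witt groups. Let $N_0$ be the cokernel of $N(S_1)\to N(S)$. Then $W(K)\otimes N_0=M(U_K)$. By faithful flatness, $N_0$ is the image of $N(S)$ in $M(U_K)$.

Given a $k$-homomorphism $g:U\to W_m$, repeat this with the embedding $U\to S\times W_m$. We get a module containing $N_0$ and $g$, with the same base change to $W(K)$. It equals $N_0$ by faithful flatness. Hence $N(U)=N_0$.

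It follows that $N(U)$ is finitely generated over $\Lambda[F]$. The maps $f$ and $v$ restrict to it, because $F$ and $V$ preserve homomorphisms defined over $k$. Exactness descends from $M$. ∎

The proof also shows that $N(\mathbb G_a)=R$ and $N(U_{k_s})=N(U)_s$.

**Proposition 5.2.** *The functor $N$ is an anti-equivalence from unipotent groups to $\mathcal N$.*

*Proof.* In this proof, Ext groups of groups are taken in the category of unipotent groups. Call $H$ *good* if, for every unipotent $U$, the map
$$\operatorname{Ext}^j(U,H)\to\operatorname{Ext}^j_{\mathcal N}(N(H),N(U))$$
is bijective for $j\le1$ and injective for $j=2$.

We show that $\mathbb G_a$ is good. By Lemma 3.1, $\operatorname{Ext}^1(-,\mathbb G_a)$ takes monomorphisms to surjections. So $\operatorname{Ext}^2(U,\mathbb G_a)=0$ in this category too.

For $N\in\mathcal N$, we have $\operatorname{Hom}(R,N)=\ker v$. Given an extension of $R$ by $N$, lift $1\in R$ to an element $e$ and take the class of $ve\in N'$ modulo $vN$. This defines an injection $\operatorname{Ext}^1_{\mathcal N}(R,N)\to\operatorname{coker}v$. For $N=N(U)$ we obtain $k$-linear maps
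$$\operatorname{Hom}(U,\mathbb G_a)\to\ker v,\qquad\operatorname{Ext}^1(U,\mathbb G_a)\to\operatorname{coker}v .$$
By (a) and Proposition 5.1, they commute with base change to $K$. Over $K$ they are bijective by (P3), since $M(\mathbb G_a)=\mathbb D/\mathbb DV$. So they are bijective over $k$, and $\mathbb G_a$ is good.

By the five lemma, the kernel of an epimorphism of good groups is good, and so is an extension of good groups. By (P2), all unipotent groups are good. In particular $N$ is fully faithful, and its essential image is closed under cokernels and extensions.

An object with $v=0$ is the cokernel of a map $R^s\to R^r$. Every object of $\mathcal N$ is an iterated extension of such objects, using the filtration by $\ker v^m$. So $N$ is essentially surjective. ∎

**Lemma 5.3.** *Let $N_1,N_2\in\mathcal D$, and let $h:N_1\to N_2$ be a linear map compatible with $f$ and $v$. Suppose that $N_1$ is nilpotent, or that $v$ is bijective on $N_2$. Then $h$ is compatible with $\nabla$.*

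*Proof.* The map $\delta=\nabla_i\circ\sigma^*h-\sigma^*h\circ\nabla_i$ is linear. By (1), $\delta\iota=\iota f\delta v$. That is, $\delta=\sigma^*\epsilon$ with $\epsilon=f\delta v$. So $\epsilon=f\,(\sigma^*\epsilon)\,v$, and by iteration $\epsilon=f^m(\sigma^{m*}\epsilon)v^m$. For large $m$, either $v^m=0$ on $N_1$ or $f^m=p^m(v^m)^{-1}=0$ on $N_2$. Hence $\delta=0$. ∎

On $N(W_n)'=\Lambda\otimes_{\mathbb Z_p}L^0$, the operators $\partial_i\otimes1$ satisfy (1). By Lemma 5.3 they pass to cokernels of maps between sums of such modules. So every object of $\mathcal N$ has a connection satisfying (1). By the same lemma it is unique, and all morphisms respect it.

This proves Theorem B for unipotent groups. It also shows that
$$\nabla_i(1\otimes g)=0\quad\text{for every $k$-homomorphism }g:U\to W_n.\tag{8}$$

## 6. Proof of Theorem C(1)

The key point is the following relation between symbols.

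**Lemma 6.1.** *For $b\in k^\times$, the class $\xi=\langle[b]\circ F^n,b\rangle\in E^2(W_n)$ is zero.*

*Proof.* Put $S=W_n$. View $\xi$ as an extension of fppf sheaves, and apply its two connecting maps to $\mathrm{id}\in S(S)$. This gives a class $\beta\in H^2(S,\mathbb G_m)$. Since $S$ is regular, this group injects into $\operatorname{Br}k(S)$.

We first show that $\beta=0$. Up to sign, $\beta$ is the class of the cyclic algebra $\big[\,[b]F^nx,\ b\,\big)$, where $x=(x_0,\dots,x_{n-1})$ is the generic point of $S$. Put $c_j=b\,x_j^{p^{n-j}}$. Then
$$[b]F^nx=\sum_jV^j\big[b^{p^j}x_j^{p^n}\big]=\sum_jF^jV^j[c_j].$$
The vector $V^j[c_j]$ is killed by $p^{n-j}$, and $c_j/b$ is a $p^{n-j}$-th power. Therefore
$$\pm\beta=\sum_j\big[V^j[c_j],\,b\big)=\sum_j\big[V^j[c_j],\,c_j\big).$$
Each term vanishes by a classical relation of Witt. To check it, work over the global field $\mathbb F_p(c)$. The algebra $[V^j[c],c)$ is unramified outside $0$ and $\infty$, and its character is trivial in the completion at $0$. So it splits by the reciprocity law.

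We now deduce that $\xi=0$. The class $\xi$ vanishes over $k'=k(b^{1/p^n})$. By (5), it is the image of some $\eta\in\operatorname{Ext}^1(S,Q)$, where $Q=(\operatorname{Res}_{k'/k}\mathbb G_m)/\mathbb G_m$. The map $H^1(S,Q)\to H^2(S,\mathbb G_m)$ is injective, because $\operatorname{Pic}(S_{k'})=0$. It sends the torsor underlying $\eta$ to $\pm\beta=0$. So $\eta$ has a section as a scheme, and is given by a cocycle $S\times S\to Q$.

Every morphism from an affine space to $Q$ lifts to $\operatorname{Res}_{k'/k}\mathbb G_m$, and is therefore constant. Hence $\eta=0$ and $\xi=0$. ∎

Let $N=N(U)$, and define
$$\tau_U:N'^{(I)}\to E^2(U),\qquad w\mapsto\sum_i\langle fw_i,t_i\rangle .$$

*Step 1: $\tau_U$ factors through $H^2(N)$.* It kills the image of $1-\varphi$, because $f\varphi=Ff$. It remains to show that it kills $(\nabla_iy)_i$.

The group $N'$ is generated by the elements $a\otimes g$, with $g:U\to W_n$ defined over $k$ and $a\in\Lambda_n$. By (4), $\sigma^n(c)\otimes g=1\otimes(c\circ g)$ for $c\in W_n(k)$. So by (7) we may assume $y=t^\alpha\otimes g$. Then $\nabla_iy=\alpha_iy$ by (8). Let $b=t^\alpha\in k^\times$. Using (4) again,
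$$\tau_U(\nabla y)=\langle t^\alpha\cdot Fg,\,b\rangle=\langle[b^{p^{1-n}}]\circ Fg,\,b\rangle=\langle[b]\circ F^ng,\,b\rangle .$$
This is the pullback along $g$ of the class in Lemma 6.1, so it vanishes.

*Step 2: the case $U=\mathbb G_a$.* Here $N=R$ and $v=0$. Use $f$ to identify $N'$ with $RF$. Then $\iota$ and $\varphi$ become left multiplication by $F$, and $\nabla_i$ acts on coefficients by $\partial_i$.

Each $y\in RF$ is uniquely of the form $Fy_0+\sum_{\alpha\in B}t^\alpha Fy_\alpha$ with $y_0,y_\alpha\in R$. The map $d^0$ is injective, and its image consists of the pairs $(Fy_0,0)$. Also $d^1(y,w)=\rho(w,(y_\alpha))$. So (2) is quasi-isomorphic to the complex
$$(RF)^{(I)}\oplus R^{(B)}\xrightarrow{\ \rho\ }(RF)^{(I)}$$
in degrees $1,2$. This is a subcomplex of $R^{(I)}\oplus R^{(B)}\to R^{(I)}$, and the quotient $k^{(I)}\xrightarrow{-1}k^{(I)}$ is acyclic. By Proposition 4.1, $H^1(R)=0$ and $\tau_{\mathbb G_a}:H^2(R)\to E^2(\mathbb G_a)$ is bijective.

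*Step 3: the general case.* The complex (2) is exact as a functor of $N$. Call a group *split* if it is an iterated extension of copies of $\mathbb G_a$. On split groups, both $E^j$ and $H^j(N(-))$ vanish for $j\ne2$. So $\tau$ is bijective for split groups, by induction.

Embed $U$ in a product $S$ of Witt groups. Both $S$ and its quotient $S/U$ are split. We get exact sequences
$$0\to E^1(U)\to E^2(S/U)\to E^2(S)\to E^2(U)\to0,$$
$$0\to H^1(N(U))\to H^2(N(S/U))\to H^2(N(S))\to H^2(N(U))\to0,$$
and $H^0(N(U))=0$. The maps $\tau$ identify the two middle terms, and hence the outer terms.

Given a map $U\to U_1$ and embeddings $U\subset S$ and $U_1\subset S_1$, the embedding $U\subset S\times S_1$ maps to both. This shows that the isomorphisms are natural and independent of $S$. ∎

Over $k_s$ these isomorphisms are $\Gamma$-equivariant, since they depend only on the $p$-basis, which $\Gamma$ fixes.

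## 7. Proofs of Theorem B and Corollary D

**Proof of Corollary D(1).** By (P1), an affine group amounts to a triple $(D(X),U,\xi)$ with $\xi\in\operatorname{Ext}^1(U,D(X))$. A morphism is a pair of homomorphisms compatible with the classes $\xi$.

Over $k_s$, pushout along characters gives a map
$$\operatorname{Ext}^1(U,D(X))\to\operatorname{Hom}(X,E^1(U)).$$
It is bijective for $X=\mathbb Z$. It is bijective for $X=\mathbb Z/m$ by the Kummer sequence, since $E^0(U)=0$. So it is always bijective.

These extensions have no nontrivial automorphisms. Hence a $\Gamma$-invariant class over $k_s$ carries a unique descent datum. With Theorem C, we obtain
$$\operatorname{Ext}^1_k(U,D(X))=\operatorname{Hom}_\Gamma\big(X,H^1(N(U)_s)\big),\tag{9}$$
naturally in $U$ and $X$. ∎

**Proof of Theorem B.** The $p$-groups correspond to the triples $(X,N,c)$ with $X$ finite of $p$-power order. We show that $\mathcal D$ is equivalent to the same category of triples.

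*Step 1: decomposition.* Let $P\in\mathcal D$ be killed by $p^r$. The submodules $\ker v^m$ are compatible with $f$ and $v$, and they stabilize by noetherianity. Their union $N$ is a nilpotent subobject of $P$, by Lemma 5.3.

On $P/N$ the map $v$ is injective. Since $v^rf^r=p^r=0$, we get $F^r=0$ on $P/N$. So $P/N$ has finite length. As $\sigma^*$ preserves length, $v$ is bijective on $P/N$. There are no nonzero morphisms, in either direction, between nilpotent modules and modules with bijective $v$.

*Step 2: modules with bijective $v$.* We use the classification of étale Frobenius modules [Fo, A.1.2]. It says that the finite length $\Lambda$-modules with an isomorphism $v$ to their $\sigma$-pullback are equivalent to finite $\Gamma$-modules $X$ of $p$-power order. The equivalence is
$$X\mapsto N_X=(\Lambda_s\otimes X)^\Gamma,\qquad vx=\iota x\ \text{ for }x\in X.$$
Necessarily $f=pv^{-1}$. The connection with $\nabla_i\iota x=0$ for $x\in X$ satisfies (1). By Lemma 5.3 it is the only one, and all morphisms respect it.

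It remains to prove the analogue of (9): for nilpotent $N$,
$$\operatorname{Ext}^1_{\mathcal D}(N_X,N)=\operatorname{Hom}_\Gamma(X,H^1(N_s)).\tag{10}$$
The ring $\Lambda_s/p^n$ is a union of finite étale Galois extensions of $\Lambda_n$. So the descent argument used for (9) reduces (10) to the case $k=k_s$.

*Step 3: extensions.* Let $P$ be an extension of $N_X$ by $N$. For $x\in X$ choose a lift $e\in P$, and put
$$y=ve-\iota e\in N',\qquad w_i=\nabla_ive\in N'.$$
By (1), $\nabla_iy=w_i-\varphi w_i$, so $(y,w)$ is a cocycle of (2). Changing $e$ by $\nu\in N$ changes it by $d^0\nu$. This defines the map in (10), naturally in $X$ and $N$.

By additivity we may assume $X=\mathbb Z/q$ and $x=1$. Then $\nu=qe$ lies in $N$ and satisfies $d^0\nu=q(y,w)$. This determines $\nu$, because $H^0(N)=0$. We have
$$P=(N\oplus\Lambda e)/\Lambda(qe-\nu),$$
$$ve=\iota e+y,\qquad f\iota e=pe-fy,\qquad\nabla_i\iota e=\varphi w_i.\tag{11}$$
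So the cocycle determines the extension, and the map is injective.

Conversely, let $(y,w)$ be a cocycle with $q(y,w)=d^0\nu$. Define $f,v,\nabla$ on $N\oplus\Lambda e$ by (11). Then $fv=p$ and $vf=p$. Also $\nabla_ive=\varphi w_i+\nabla_iy=w_i$, so (1) holds. The element $e'=qe-\nu$ satisfies
$$ve'=\iota e',\qquad f\iota e'=pe',\qquad\nabla_i\iota e'=0.$$
So the structure passes to the quotient by $\Lambda e'$. This quotient is an extension with cocycle $(y,w)$, which proves (10) and the theorem. ∎

**Proof of Corollary D(2).** Over $K$ the group is $D(X)\times U$. The first factor is smooth and connected exactly when $X$ is torsion-free.

The group $U$ is smooth exactly when its Frobenius is an epimorphism, that is, when $f$ is injective. It is connected exactly when $\operatorname{Hom}(U_{k_s},\mathbb Z/p)=0$. This Hom group is $\{\nu\in N_s:F\nu=\nu,\ v\nu=0\}$. If $F\nu=\nu$, then $v\nu=p\,\iota\nu$. So the Hom group is the $p$-torsion in the fixed subgroup of $F$, and it vanishes exactly when that subgroup does. ∎

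**Proof of Corollary D(3).** The group $G$ is pseudo-reductive exactly when $G(k_s)[p]$ is finite. Indeed, the Zariski closure of $G(k_s)[p]$ is a smooth unipotent $k$-subgroup. Conversely, a nonzero smooth connected unipotent group has infinitely many $k_s$-points of order $p$.

Over $k_s$, the group $G(k_s)[p]=\operatorname{Hom}(\mathbb Z/p,G)$ consists of the maps $\mathbb Z/p\to U$ along which all classes in $c(X)$ pull back to zero. We have $N(\mathbb Z/p)=k_s$, with $F$ the $p$-th power map, $f$ bijective and $v=0$. So maps $\mathbb Z/p\to U$ correspond to linear maps $u:N_s\to k_s$ commuting with $F$. Compatibility with $v$ is automatic, because $f$ is bijective on $k_s$.

A cocycle $(y,w)$ for the module $k_s$ is a coboundary exactly when $w=0$, since $\nabla y=0$ forces $y\in\iota(k_s)$. Hence $u$ kills the class of $(y^l,w^l)$ exactly when $u(fw_i^l)=0$ for all $i$. ∎

## 8. Proof of Theorem E

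Let $[k:k^p]=p$, with $p$-basis $t$. Suppose first that $k=k_s$, and let $U$ be a smooth unipotent group with $\operatorname{Hom}(\mathbb G_a,U)=0$.

Let $U_1$ be the Zariski closure of $U(k)[p]$. It is smooth and killed by $p$, so its Verschiebung is zero. We have $(U/U_1)(k)=U(k)/U(k)[p]$. So multiplication by $p$ induces a map $U/U_1\to U$ that is injective on $k$-points. Consequently
$$\operatorname{Hom}(\mathbb G_a,U/U_1)=0.\tag{12}$$

**Lemma 8.1.** *Under these hypotheses, $E^2(U)=0$.*

*Proof.* By (12) and induction on the exponent of $U$, we may assume that $U$ has zero Verschiebung. Choose a resolution (3), given by an $s\times r$ matrix over $R$ with columns $P_j=\sum_ec_{j,e}F^e$, where $c_{j,e}\in k^s$. By Proposition 3.2 and Corollary 4.2, $E^2(U)$ is the cokernel of
$$\Psi:\Omega^s\to\Omega^r,\qquad\omega\mapsto\Big(\sum_eC^e(c_{j,e}\cdot\omega)\Big)_j .$$

No column is zero, because $\operatorname{Hom}(\mathbb G_a,U)=0$. Let $c_jF^{d_j}$ be the leading term of $P_j$. Choose the coordinates on $\mathbb G_a^r$ so that $\sum d_j$ is minimal. We claim that
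$$\sum_jc_j\lambda_j^{p^{d_j}}=0\text{ with }\lambda_j\in k\quad\Longrightarrow\quad\text{all }\lambda_j=0.\tag{13}$$
Otherwise choose $l$ with $\lambda_l\ne0$ and $d_l$ maximal among such indices. Replacing $P_l$ by $\sum_{\lambda_j\ne0}P_j\lambda_jF^{d_l-d_j}$ is an invertible column operation that lowers $d_l$, a contradiction.

For each $e$, the pairing $(c,\eta)\mapsto C^e(c\eta)^{p^e}$ on $k\times\Omega$ is perfect over $k^{p^e}$. So the map $\eta\mapsto(C^e(t^b\eta))_{0\le b<p^e}$ is a bijection $\Omega\to\Omega^{p^e}$.

Let $d=\max d_j$. By this bijection, we may replace each $P_j$ by the columns $P_jt^bF^{d-d_j}$, for $0\le b<p^{d-d_j}$, without changing the cokernel of $\Psi$. All columns now have degree $d$. By (13), their leading coefficients $c_jt^{bp^{d_j}}$ are linearly independent over $k^{p^d}$. We keep the notation $c_{j,e}$ for the new coefficients.

Choose a $k^{p^d}$-basis $(\omega_a)$ of $\Omega^s$, and write $\omega=\sum_a u_a^{p^d}\omega_a$ with $u_a\in k$. Then
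$$\Psi(\omega)_j=\sum_{a,e}u_a^{p^{d-e}}\,C^e(c_{j,e}\cdot\omega_a).$$
In the coordinates $u_a$, this is a homomorphism of vector groups. Its linear part is $\omega\mapsto(C^d(c_{j,d}\cdot\omega))_j$. This is surjective, by the linear independence of the $c_{j,d}$ and the perfectness of the pairing. So the homomorphism is smooth and surjective. Since $k=k_s$, it is surjective on $k$-points. ∎

**Proof of Theorem E.** Now let $k$ be any field with $[k:k^p]=p$, and let $U$ be wound. It stays wound over $k_s$ [CGP, B.3.2]. We claim that for every nonzero smooth connected $Z\subset U_{k_s}$, some class in $E^1(U_{k_s})$ has nonzero restriction to $Z$.

Replacing $Z$ by the last nonzero $p^jZ$, we may assume that $Z\subset U_1^0$, where $U_1\subset U_{k_s}$ is as above. The group $U_1^0$ is wound and killed by $p$. By Rosengarten's theorem for such groups [Ro2], it has a pseudo-reductive commutative extension by a torus, and this torus is split over $k_s$. The extension does not split over $Z$. So some class in $E^1(U_1^0)$ is nonzero on $Z$.

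By (12), and since $U_1/U_1^0$ is étale, Lemma 8.1 applies to $U_{k_s}/U_1^0$. Hence the class extends to $U_{k_s}$. This proves the claim.

Choose an extension $G$ of $U$ by a $k$-torus whose largest smooth connected unipotent subgroup $Z$ has minimal dimension. The group $Z$ embeds in $U$. Suppose $Z\ne0$, and choose $\xi\in E^1(U_{k_s})$ that is nonzero on $Z_{k_s}$. Let $X$ be the free abelian group on the finite $\Gamma$-orbit of $\xi$. By (9), the map $X\to E^1(U_{k_s})$ defines an extension $G'$ of $U$ by a torus, and $G'$ does not split over $Z$.

The largest smooth connected unipotent subgroup of $G\times_UG'$ embeds in $Z$. It is not all of $Z$, since $G'$ does not split over $Z$. This contradicts minimality. So $Z=0$ and $G$ is pseudo-reductive. ∎

## 9. Proof of Theorem F

Characteristic $0$ is covered by [Br3], so we keep the assumption that $k$ has characteristic $p$.

*Step 1: every group $H$ embeds in a group $H'$ with $H\subset pH'$.* By (P1) and (P2), an affine group embeds in $W_n^r\times(\operatorname{Res}_{k'/k}\mathbb G_m)^s$ for some finite $k'/k$. For these groups the claim follows from $W_n=pW_{n+1}$ and Lemma 2.2. In general $H=H[p^m]+D$, with $D=pD$ as in (6). We take the pushout of $H$ along such an embedding of the affine group $H[p^m]$.

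*Step 2: a projective object $P$ of $\operatorname{Pro}(\mathcal C_k)$ has $P[p]=0$.* Let $P\to H$ be a map to a group, and let $H'$ be as in Step 1. By projectivity, the composite $P\to H'$ is divisible by $p$. So it kills $P[p]$. As $P$ is the limit of its algebraic quotients, $P[p]=0$.

*Step 3: conclusion.* Let $\mathcal F$ be the category of finite groups. Let $\pi:\operatorname{Pro}(\mathcal C_k)\to\operatorname{Pro}(\mathcal C_k/\mathcal F)$ be the quotient functor, and let $\lambda$ be its left adjoint. We use the following results from [Br1], [Br2, §2] and [Br3, §2].

* Both $\pi$ and $\lambda$ preserve projectives, and $\operatorname{hd}\operatorname{Pro}(\mathcal C_k/\mathcal F)=1$.
* $\varpi_1(Y)=\ker(\lambda\pi Y\to Y)$.
* The $\varpi_i$ commute with filtered limits, and for $i\geq1$ they vanish on finite groups.

Let $G$ be a group. Choose an exact sequence $0\to Y\to P\to G\to0$ with $P$ projective. Then $\pi Y$ is projective, and so is $\lambda\pi Y$. Hence $\varpi_2(G)=\varpi_1(Y)\subset\lambda\pi Y$ has no $p$-torsion, by Step 2. So $\varpi_2(G)=0$ if $G$ is a $p$-group.

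If $G$ is semi-abelian, multiplication by any $m\geq 1$ is an epimorphism with finite kernel. So the profinite group $\varpi_2(G)$ is divisible, hence zero.

Every group is an iterated extension of semi-abelian varieties, $p$-groups and finite groups. Thus $\varpi_2$ vanishes on $\mathcal C_k$, and by limits on $\operatorname{Pro}(\mathcal C_k)$. Dimension shifting gives $\varpi_i=0$ for all $i\ge2$. ∎
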